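\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{indentfirst}
\setlist[itemize]{noitemsep, topsep=0pt}

\newcommand{\sm}{\setminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{A single-exponential $\chi$-binding function\\ for graphs with no odd hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An odd hole is an induced cycle of odd length at least~5. Scott and Seymour proved a conjecture of Gy\'arf\'as by showing that the graphs with no odd hole are $\chi$-bounded. Their binding function is doubly exponential in the clique number~$\omega$.

We prove that these graphs have chromatic number at most $2^{4\omega^2}$. This follows from a second result: their vertices can be colored with $2^{O(\omega)}$ colors so that no maximal clique with at least two vertices is monochromatic.
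\end{abstract}

\section{Introduction}

We write $\chi(G)$ for the chromatic number of a graph $G$ and $\omega(G)$ for its clique number. A \emph{hole} is an induced cycle of length at least~4, and it is \emph{odd} when its length is odd. By the strong perfect graph theorem~\cite{CRST}, $\chi(G)=\omega(G)$ whenever neither $G$ nor its complement has an odd hole. Gy\'arf\'as~\cite{Gyarfas} proposed to study what remains of this equality under weaker assumptions. A class closed under taking induced subgraphs is \emph{$\chi$-bounded} if some function $f$, called a \emph{$\chi$-binding function}, satisfies $\chi(G)\leq f(\omega(G))$ for all its members~$G$.

Since there are graphs of large girth and large chromatic number, it is natural to forbid a graph together with its subdivisions. A graph $H$ is \emph{weakly pervasive} if the graphs with no induced subdivision of $H$ form a $\chi$-bounded class. Scott~\cite{Scott} proved that trees are weakly pervasive and conjectured that all graphs are. This holds for cycles~\cite{LongHoles}, but Pawlik et al.~\cite{Pawlik} refuted it in general with the graphs of Burling~\cite{Burling}. Pournajafi and Trotignon~\cite{PT} used the structure of Burling graphs to obtain many more counterexamples, among them $K_5$. In the other direction, Abrishami et al.~\cite{Abrishami} showed that in broad classes, cliques and Burling graphs are the only causes of a large chromatic number.

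These works are about the existence of a binding function. When one exists, the next question is how large it must be, and the known proofs often give enormous functions. We address this question for the class that lies closest to perfect graphs. It is obtained by forbidding only the odd subdivisions of $C_5$, that is, the odd holes.

Gy\'arf\'as~\cite{Gyarfas} conjectured that the graphs with no odd hole are $\chi$-bounded. Scott and Seymour~\cite{OddHoles} proved it with the bound
\[
\chi(G)\leq 2^{2^{\omega(G)+2}}.
\]
The truth is believed to be much smaller. Ho\`ang and McDiarmid~\cite{HM} conjectured that if such a graph has an edge, then it can be partitioned into two induced subgraphs of smaller clique number, which would give $\chi(G)\leq 2^{\omega(G)-1}$. A bound of the form $2^{O(\omega^2)}$ is reported in the survey~\cite{Survey} for the much smaller class of graphs with no induced subdivision of $C_5$. For the whole class, we know of no earlier bound that is better than doubly exponential. We remove one exponential.

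\begin{theorem}\label{thm:main}
Every graph $G$ with no odd hole satisfies $\chi(G)\leq 2^{4\omega(G)^2}$.
\end{theorem}

So a graph of chromatic number $k$ with no odd hole has a clique of size at least $\frac12\sqrt{\log_2 k}$, where~\cite{OddHoles} gives about $\log_2\log_2 k$. We deduce Theorem~\ref{thm:main} from the following weak form of the conjecture of Ho\`ang and McDiarmid.

\begin{theorem}\label{thm:cliques}
Let $G$ be a graph with no odd hole and no isolated vertex, and let $w=\omega(G)$. Then $V(G)$ can be colored with $4w^3\,32^{w}$ colors so that no maximal clique is monochromatic.
\end{theorem}

We do not reach the conjectured bound $2^{O(\omega)}$, and we do not decide which graphs are weakly pervasive.

Let us explain where the exponential is saved. The proof in~\cite{OddHoles} considers a level of a breadth-first search and replaces the previous level by one of its color classes. The number of these classes is only bounded by induction on $\omega$, so the bound for $\omega$ is about the square of the bound for $\omega-1$. We never color the previous level properly. Instead, we look for colorings in which every monochromatic clique has a common neighbor in that level. This property can be proved by a separate induction on the clique numbers of the two levels, in which each step costs only a constant factor.

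Several ingredients come from earlier work. The use of levels, of minimal covers, and of a cograph that records the parities of paths is due to Scott and Seymour~\cite{OddHoles}. Ordering a cover and keeping the vertices that touch a large connected set of later vertices is an idea from~\cite{Rainbow} and~\cite{LongOdd}. Apart from two standard facts on cographs, we prove everything that we use. After the tools of Section~\ref{sec:tools}, the proof has four parts:
\begin{itemize}
\item[-] the double induction, for what we call even covers, in Section~\ref{sec:even},
\item[-] a lemma on the parities of induced paths, in Section~\ref{sec:parity},
\item[-] the reduction of a level to even covers, in Section~\ref{sec:levels},
\item[-] the proofs of the two theorems, in Section~\ref{sec:main}.
\end{itemize}

\section{Notation and tools}\label{sec:tools}

\subsection*{Paths and covers}

Graphs are finite and simple. A path is \emph{even} or \emph{odd} according to its number of edges. It is a path \emph{through $X$} if all its internal vertices are in $X$. We write $N(v)$ for the set of neighbors of $v$. We apply to a vertex set the terms defined for the subgraph that it induces, so we speak of its components and of its clique number $\omega(X)$. Cliques are non-empty. Two disjoint sets are \emph{complete} to each other if all edges between them are present, and \emph{anticomplete} if none is.

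A set $Y$ \emph{covers} a set $C$ if they are disjoint and every vertex of $C$ has a neighbor in $Y$. Colorings need not be proper, and parts of a partition may be empty. A coloring of $C$ is \emph{$Y$-good} if for every monochromatic clique $K\subseteq C$, some vertex of $Y$ is complete to $K$.

We use two observations without further mention. If each set $C_i$ has a $Y$-good coloring with $k_i$ colors, then $\bigcup_i C_i$ has one with $\sum_i k_i$ colors. If moreover the sets $C_i$ are pairwise anticomplete, then $\max_i k_i$ colors are enough.

\subsection*{Cographs}

A \emph{cograph} is a graph with no induced $P_4$, the path on four vertices. Distinct vertices $p$ and $q$ are \emph{twins} if $N(p)\sm\{q\}=N(q)\sm\{p\}$.

\begin{lemma}[see~\cite{Cographs}]\label{lem:cograph}
Every cograph with at least two vertices has a pair of twins. Every cograph has a transitive orientation.
\end{lemma}

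The next lemma will be applied three times, to three consecutive levels.

\begin{lemma}\label{lem:orient}
Let $X$ be a set of vertices of a graph $G$ with $\omega(X)\leq w$, let $J$ be a cograph, and let $\psi\colon X\to V(J)$. Suppose that $G[X]$ has no induced path $xx'x''$ such that $\psi(x)$, $\psi(x')$, $\psi(x'')$ are pairwise adjacent in $J$. Then $X$ can be partitioned into $w$ sets, none of which contains adjacent vertices $x,x'$ with $\psi(x)\psi(x')\in E(J)$.
\end{lemma}

\begin{proof}
Fix a transitive orientation of $J$. For $x,x'\in X$, write $x\to x'$ if $xx'\in E(G)$ and $J$ has an arc from $\psi(x)$ to $\psi(x')$. If $x\to x'\to x''$, then $J$ has an arc from $\psi(x)$ to $\psi(x'')$. The assumption then gives $xx''\in E(G)$, so $x\to x''$. Hence $\to$ is a strict partial order whose chains are cliques of $G$. Partition $X$ according to the size of a longest chain ending at each vertex.
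\end{proof}

\section{Even covers}\label{sec:even}

An \emph{even cover} in a graph is a pair $(Y,C)$ such that $Y$ covers $C$ and every induced path through $C$ between two non-adjacent vertices of $Y$ is even. If $Y'\subseteq Y$ covers $C'\subseteq C$, then $(Y',C')$ is also an even cover.

Let $\theta(a,b)$ be the least number, a priori possibly infinite, such that for every even cover $(Y,C)$ in any graph, with $\omega(C)\leq a$ and $\omega(Y)\leq b$, the set $C$ has a $Y$-good coloring with $\theta(a,b)$ colors. If $a=0$ or $b=0$, then $C$ is empty, so $\theta(a,b)=0$. In this section we prove that $\theta(a,b)<4^a8^b$.

Fix $a,b\geq 1$ and an even cover $(Y,C)$ with $\omega(C)\leq a$ and $\omega(Y)\leq b$. For $c\in C$, put $D(c)=N(c)\cap Y$, and for $X\subseteq C$, put $D(X)=\bigcup_{c\in X}D(c)$.

\begin{lemma}\label{lem:edge}
If $c,c'\in C$ are adjacent, then $D(c)\sm D(c')$ is complete to $D(c')\sm D(c)$.
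\end{lemma}

\begin{proof}
If $y\in D(c)\sm D(c')$ and $z\in D(c')\sm D(c)$ are non-adjacent, then $ycc'z$ is an odd induced path through $C$.
\end{proof}

A subset of $Y$ is \emph{$k$-dominated} if it is included in $N(v_1)\cup\dots\cup N(v_k)$ for some $v_1,\dots,v_k\in Y$, not necessarily distinct.

\begin{lemma}\label{lem:dominated}
If $X\subseteq C$ and $D(X)$ is $k$-dominated, then $X$ has a $Y$-good coloring with $k\,\theta(a,b-1)$ colors.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k$ be as in the definition. Each set $Y\cap N(v_i)$ has clique number at most $b-1$, and $X$ is the union of $k$ sets, each covered by one of them.
\end{proof}

\subsection*{Thin vertices}

A vertex $c\in C$ is \emph{thin} if $D(c)$ is 2-dominated. The following lemma shows that one color is enough for all the other vertices.

\begin{lemma}\label{lem:thin}
Let $K\subseteq C$ be a clique. If no vertex of $Y$ is complete to $K$, then $K$ contains a thin vertex.
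\end{lemma}

\begin{proof}
Choose $p\in K$ with $D(p)$ minimal for inclusion. Choose $u\in D(p)$ with as few non-neighbors in $K$ as possible, and let $p'\in K$ be a non-neighbor of $u$. Since $u\in D(p)\sm D(p')$, the choice of $p$ gives a vertex $v\in D(p')\sm D(p)$. We claim that $D(p)\subseteq N(u)\cup N(v)$.

Let $y\in D(p)$. If $y$ is not adjacent to $p'$, then it is adjacent to $v$, by Lemma~\ref{lem:edge} applied to the edge $pp'$. So suppose that $y$ is adjacent to $p'$. It has at least as many non-neighbors in $K$ as $u$, so some $q\in K$ is adjacent to $u$ and not to $y$. By Lemma~\ref{lem:edge} applied to the edge $p'q$, the vertices $y$ and $u$ are adjacent.
\end{proof}

\subsection*{Active and passive vertices}

Number the vertices of $Y$ arbitrarily, so that $Y=\{1,\dots,n\}$. For $c\in C$, put $\varphi(c)=\min D(c)$, and for $t\in Y$, put $D_t(c)=D(c)\cap\{1,\dots,t\}$.

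A thin vertex $c$ is \emph{active} if there are a connected set $A\subseteq C$ and a vertex $p\in C\sm A$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\varphi(x)>\varphi(c)$ for all $x\in A\cup\{p\}$,
\item $p$ is adjacent to $c$ and has a neighbor in $A$, and $c$ has no neighbor in $A$,
\item $D(A)$ is not 4-dominated.
\end{enumerate}
The other thin vertices are \emph{passive}.

\begin{lemma}\label{lem:passive}
The set of passive vertices has a $Y$-good coloring with $1+\theta(a-1,b)+4\,\theta(a,b-1)$ colors.
\end{lemma}

\begin{proof}
It is enough to color a component $X$ of this set. Let $t$ be the minimum of $\varphi$ on $X$, and let $X_0=\{x\in X:\varphi(x)=t\}$. The vertex $t$ is complete to $X_0$, so one color is enough for $X_0$.

Let $Q$ be a component of $X\sm X_0$. Some $c\in X_0$ has a neighbor in $Q$. The set $Q\cap N(c)$ has clique number at most $a-1$, so $\theta(a-1,b)$ colors are enough for it. Let $A$ be a component of $Q\sm N(c)$. As $Q$ is connected, some $p\in Q\cap N(c)$ has a neighbor in $A$. Then $c$, $A$ and $p$ satisfy (i) and (ii). Since $c$ is passive, $D(A)$ is 4-dominated, and by Lemma~\ref{lem:dominated}, $4\,\theta(a,b-1)$ colors are enough for $A$. We reuse the same colors for all choices of $A$, and then for all choices of $Q$.
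\end{proof}

A \emph{$t$-conflict} is an edge $cc'$ of $C$ such that neither of $D_t(c)$ and $D_t(c')$ includes the other.

\begin{lemma}\label{lem:propagate}
Let $c$ be an active vertex and let $t=\varphi(c)$. Let $B$ be a set of thin vertices containing $c$, any two of which are joined by a path in $B$ made of $t$-conflicts. Then $\omega(B)\leq a-1$.
\end{lemma}

\begin{proof}
Let $A$ and $p$ be as in the definition of an active vertex. Call a vertex \emph{attached} if it lies outside $A\cup\{p\}$, is adjacent to $p$, and has no neighbor in $A$. The vertex $c$ is attached. We prove that if $c_1\in B$ is attached and $c_1c_2$ is a $t$-conflict, then $c_2$ is attached. It follows that $p$ is complete to $B$, which proves the lemma.

Choose $y\in D_t(c_1)\sm D(c_2)$ and $z\in D_t(c_2)\sm D(c_1)$. By (i), $y$ and $z$ have no neighbor in $A\cup\{p\}$. In particular $c_2\notin A\cup\{p\}$. Since $c_1$ is thin, (iii) gives a vertex
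\[
u\in D(A)\sm\bigl(D(c_1)\cup N(y)\cup N(z)\bigr).
\]
It has a neighbor in $A$, so it is distinct from $y$ and $z$. It is not adjacent to $c_2$, for otherwise Lemma~\ref{lem:edge} would make it adjacent to $y$.

Suppose that $c_2$ has a neighbor in $A$. Let $P$ be a shortest path in $A\cup\{u\}$ from $u$ to a neighbor of $c_2$. Extending $P$ by $c_2,z$ gives an induced path, and so does extending it by $c_2,c_1,y$. Both are paths through $C$ between non-adjacent vertices of $Y$, and their lengths differ by one, a contradiction. So $c_2$ has no neighbor in $A$.

Suppose now that $c_2$ is not adjacent to $p$. Let $P$ be a shortest path in $A\cup\{u,p\}$ from $u$ to $p$. Extending $P$ by $c_1,y$ and by $c_1,c_2,z$ again gives two induced paths whose lengths differ by one, with the same contradiction. So $c_2$ is attached.
\end{proof}

\begin{lemma}\label{lem:active}
The set of active vertices has a $Y$-good coloring with $\theta(a-1,b)$ colors.
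\end{lemma}

\begin{proof}
We partition the active vertices into sets $B_1,B_2,\dots$ as follows. Let $R_i$ be the set of active vertices outside $B_1\cup\dots\cup B_{i-1}$. If it is not empty, choose $c_i\in R_i$ with $t_i=\varphi(c_i)$ maximum. Let $B_i$ consist of the vertices that can be reached from $c_i$ by a path in $R_i$ made of $t_i$-conflicts. Note that $t_1\geq t_2\geq\cdots$.

By Lemma~\ref{lem:propagate}, $\omega(B_i)\leq a-1$. By the choice of $c_i$, the set $\{1,\dots,t_i\}$ covers $B_i$. So $B_i$ has a $\{1,\dots,t_i\}$-good coloring with $\theta(a-1,b)$ colors. Use the same colors for all $i$. We show that the resulting coloring is $Y$-good.

Let $K$ be a monochromatic clique. Choose $c\in K$ that minimizes
\[
W(c)=\sum_{y\in D(c)}2^{-y},
\]
and let $i$ be such that $c\in B_i$. Some $u\in\{1,\dots,t_i\}$ is complete to $K\cap B_i$. It remains to prove that $u$ is adjacent to every $c'\in K\sm B_i$.

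Let $c'\in B_j$ and let $h=\min(i,j)$. Both $c$ and $c'$ are in $R_h$ and exactly one of them is in $B_h$, so $cc'$ is not a $t_h$-conflict. Since $t_i\leq t_h$, it is not a $t_i$-conflict either. If $D_{t_i}(c')$ were a proper subset of $D_{t_i}(c)$, we would have
\[
W(c)-W(c')\geq 2^{-t_i}-\sum_{t_i<y\leq n}2^{-y}>0,
\]
contrary to the choice of $c$. Hence $u\in D_{t_i}(c)\subseteq D_{t_i}(c')$.
\end{proof}

Putting the three kinds of vertices together gives the result of this section.

\begin{theorem}\label{thm:even}
For all $a,b\geq 0$, we have $\theta(a,b)\leq 4^a8^b-1$.
\end{theorem}

\begin{proof}
We use induction on $a+b$. The bound holds if $a=0$ or $b=0$. Otherwise, Lemmas~\ref{lem:thin}, \ref{lem:passive} and~\ref{lem:active} give
\begin{align*}
\theta(a,b)&\leq 2+2\,\theta(a-1,b)+4\,\theta(a,b-1)\\
&\leq 2+2(4^{a-1}8^b-1)+4(4^a8^{b-1}-1)=4^a8^b-4.\qedhere
\end{align*}
\end{proof}

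\section{Parities of induced paths}\label{sec:parity}

Let $H$ be a connected graph. A set $T\subseteq V(H)$ is \emph{consistent} in $H$ if for all distinct $t,t'\in T$, all induced paths of $H$ between $t$ and $t'$ have the same parity. We denote this parity by $\pi(t,t')\in\mathbb Z/2\mathbb Z$, and we put $\pi(t,t)=0$. A pair of distinct vertices $p,q\in T$ is \emph{balanced} in $T$ if $\pi(p,x)+\pi(q,x)$ takes the same value for all $x\in T\sm\{p,q\}$. Two vertices of $T$ that are twins in $H$ form a balanced pair, because exchanging them is an automorphism of $H$.

\begin{lemma}\label{lem:balanced}
Every consistent set $T$ of five vertices in a connected graph $H$ has a balanced pair.
\end{lemma}

\begin{proof}
We use induction on $|V(H)|$. If $v\notin T$ and $H\sm v$ is connected, then $T$ is consistent in $H\sm v$, with the same parities. So we may assume that every vertex outside $T$ is a cut vertex of $H$.

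\textit{Case 1.} $H$ has no cut vertex. Then $V(H)=T$ and all degrees are at least~2. If $H$ has an induced $P_4$, both its ends are adjacent to the fifth vertex. They are then joined by induced paths of lengths 2 and~3, which is impossible. So $H$ is a cograph, and it has twins by Lemma~\ref{lem:cograph}.

\textit{Case 2.} $H$ has a cut vertex. Then it has at least two end-blocks, and their vertices that are not cut vertices of $H$ are all in $T$. So some end-block consists of a cut vertex $f$ and at most two other vertices. If there are two, the block is a triangle, and they are twins.

Otherwise, some $p\in T$ has $f$ as its only neighbor. The induced paths from a vertex $x\neq p$ to $p$ are exactly the induced paths from $x$ to $f$ in $H\sm p$, extended by the edge $fp$. If $f\in T$, this shows that the pair $p,f$ is balanced. If $f\notin T$, it shows that $T'=(T\sm\{p\})\cup\{f\}$ is consistent in $H\sm p$, with $\pi(f,x)=\pi(p,x)+1$ for all $x\in T\sm\{p\}$. By induction $T'$ has a balanced pair. Adding~1 to all the parities at one vertex does not change which pairs are balanced, so $T$ has one too.
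\end{proof}

\begin{lemma}\label{lem:oddgraph}
Let $T$ be consistent in a connected graph $H$, let $s\in T$ and let $i\in\{0,1\}$. Let $J_i$ be the graph on $T_i=\{t\in T:\pi(s,t)=i\}$ in which $t$ and $t'$ are adjacent when $\pi(t,t')=1$. Then $J_i$ is a cograph.
\end{lemma}

\begin{proof}
Suppose that $F\subseteq T_i$ induces a $P_4$ in $J_i$. Then $s\notin F$, because $s$ is isolated in $J_0$ and is not in $J_1$. By Lemma~\ref{lem:balanced}, $F\cup\{s\}$ has a balanced pair.

If this pair is $s,p$, then $\pi(p,x)$ is the same for all $x\in F\sm\{p\}$. But every vertex of a $P_4$ has both a neighbor and a non-neighbor in it. If the pair is $p,q\in F$, then $\pi(p,s)+\pi(q,s)=0$, so $p$ and $q$ are twins in $J_i[F]$. But $P_4$ has no twins.
\end{proof}

\section{From levels to even covers}\label{sec:levels}

In this section, $G$ is a connected graph with no odd hole and $w=\omega(G)$. Fix a vertex $r$, and let $L_i$ be the set of vertices at distance $i$ from $r$. Fix $k\geq 2$ and a component $C$ of $L_k$. We define three sets:
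\begin{itemize}
\item[-] $Y$ is the set of vertices of $L_{k-1}$ with a neighbor in $C$,
\item[-] $T$ is a subset of $L_{k-2}$ that covers $Y$ and is minimal with this property,
\item[-] $U=L_0\cup\dots\cup L_{k-3}$.
\end{itemize}
Then $T$ is anticomplete to $C$, and $U$ is anticomplete to $Y\cup C$. If $k=2$, then $U$ is empty and $T=\{r\}$. Otherwise $U$ is connected and covers $T$. In both cases $H=G[U\cup T]$ is connected.

\begin{lemma}\label{lem:consistent}
The set $T$ is consistent in $H$.
\end{lemma}

\begin{proof}
Let $t,t'\in T$ be distinct. If they are adjacent, the edge $tt'$ is the only induced path between them, so suppose that they are not. By the minimality of $T$, there are $d,d'\in Y$ whose only neighbors in $T$ are $t$ and $t'$ respectively. Since $C$ is connected, there is an induced path $P$ from $t$ to $t'$ through $C\cup\{d,d'\}$. Its interior is anticomplete to $V(H)\sm\{t,t'\}$. So every induced path of $H$ between $t$ and $t'$ forms a hole with $P$, and therefore has the parity of $P$.
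\end{proof}

From now on, $\pi$ denotes the parity function of $T$ in $H$.

\begin{lemma}\label{lem:stable}
The set $T$ can be partitioned into $2w$ stable sets $S$, each with the following properties:
\begin{enumerate}[label=(\roman*)]
\item the graph on $S$ whose edges are the pairs $tt'$ with $\pi(t,t')=1$ is a cograph,
\item every induced path through $Y\cup C$ between distinct $t,t'\in S$ has parity $\pi(t,t')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick $s\in T$, and define $T_i$ and $J_i$ as in Lemma~\ref{lem:oddgraph}. If $tt't''$ is an induced path of $G[T_i]$, then $\pi(t,t'')=0$. So Lemma~\ref{lem:orient} applies to $T_i$, $J_i$ and the identity map. Every edge of $G[T_i]$ is an edge of $J_i$, so the $w$ sets that we obtain are stable. They satisfy (i) by Lemma~\ref{lem:oddgraph}.

For (ii), note that $k\geq 3$ and that $t,t'$ are non-adjacent. Take an induced path from $t$ to $t'$ through $U$. It has parity $\pi(t,t')$, and it forms a hole with the given path.
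\end{proof}

Fix one of these sets $S$, and let $J$ be the cograph in (i). A \emph{parent} of a vertex of $Y$ is a neighbor of it in $S$. By (ii),
\begin{equation}\label{eq:parents}
\pi(t,t')=0\quad\text{whenever $t$ and $t'$ are parents of the same vertex.}
\end{equation}

\begin{lemma}\label{lem:common}
The set of vertices of $Y$ that have a parent can be partitioned into $w$ sets $Z$ such that any two adjacent vertices of $Z$ have a common parent.
\end{lemma}

\begin{proof}
For each such vertex $y$, choose a parent $\psi(y)$. Suppose that $yy'y''$ is an induced path and that $\psi(y),\psi(y'),\psi(y'')$ are pairwise adjacent in $J$. By~\eqref{eq:parents}, no vertex of $Y$ is adjacent to two of these three parents. So $\psi(y)\,y\,y'\,y''\,\psi(y'')$ is an even induced path, contrary to Lemma~\ref{lem:stable}(ii).

Hence Lemma~\ref{lem:orient} applies. Let $y,y'$ be adjacent vertices in one of the $w$ sets that it gives. Then $\pi(\psi(y),\psi(y'))=0$, so $\psi(y)\,y\,y'\,\psi(y')$ is not an induced path. As $S$ is stable, one of $\psi(y)$ and $\psi(y')$ is adjacent to both $y$ and $y'$.
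\end{proof}

Fix one of these sets $Z$. For each component $M$ of $Z$, let $\tau(M)$ be a parent of some vertex of $M$.

\begin{lemma}\label{lem:components}
Let $y,z\in Z$ be distinct and non-adjacent, and let $M$ and $M'$ be the components of $Z$ that contain them. Then every induced path through $C$ between $y$ and $z$ has parity $\pi(\tau(M),\tau(M'))$. In particular, it is even if $M=M'$.
\end{lemma}

\begin{proof}
Let $P$ be such a path, and let $t$ and $t'$ be any parents of $y$ and $z$ respectively. We first show that $P$ has parity $\pi(t,t')$. If one of $t,t'$ is adjacent to both $y$ and $z$, then it forms a hole with $P$, so $P$ is even. Also $\pi(t,t')=0$ by~\eqref{eq:parents}. Otherwise, adding $t$ and $t'$ to the ends of $P$ gives an induced path, and we apply Lemma~\ref{lem:stable}(ii).

Since $C$ is connected, such a path $P$ exists for all distinct non-adjacent $y,z\in Z$. So $\pi(t,t')$ does not depend on the choice of the two parents, and we denote it by $\rho(y,z)$. Adjacent vertices of $Z$ have a common parent, so for $y,z,z'\in Z$,
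\begin{equation}\label{eq:slide}
\rho(y,z)=\rho(y,z')\quad\text{if $zz'$ is an edge and $y\notin N(z)\cup N(z')$.}
\end{equation}

If $M\neq M'$, then by~\eqref{eq:slide} and the symmetry of $\rho$, the function $\rho$ is constant on $M\times M'$. Its value is $\pi(\tau(M),\tau(M'))$.

If $M=M'$, let $y_0y_1\dots y_m$ be a shortest path in $M$ from $y=y_0$ to $z=y_m$. Let $t$ be a common parent of $y_0$ and $y_1$, and let $t'$ be a common parent of $y_1$ and $y_2$. Then $\rho(y_0,y_2)=\pi(t,t')=0$ by~\eqref{eq:parents}. By~\eqref{eq:slide}, $\rho(y_0,y_j)=0$ for all $j\geq 2$.
\end{proof}

\begin{lemma}\label{lem:coverZ}
The set $C_Z$ of vertices of $C$ with a neighbor in $Z$ has a $Z$-good coloring with $w\,\theta(w,w)$ colors.
\end{lemma}

\begin{proof}
Order the components of $Z$. For $c\in C_Z$, let $M(c)$ be the first component that contains a neighbor of $c$, and put $\psi(c)=\tau(M(c))$.

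Suppose that $cc'c''$ is an induced path in $C_Z$ and that $\psi(c),\psi(c'),\psi(c'')$ are pairwise adjacent in $J$. Then $M(c)$, $M(c')$ and $M(c'')$ are distinct. By Lemma~\ref{lem:components}, every induced path through $C$ between two of these components is odd. In particular, no vertex of $C$ has neighbors in two of them. Take a neighbor $y\in M(c)$ of $c$ and a neighbor $y''\in M(c'')$ of $c''$. Then $y\,c\,c'\,c''\,y''$ is an even induced path, a contradiction.

So Lemma~\ref{lem:orient} partitions $C_Z$ into $w$ sets. Let $X$ be one of them. It is enough to give $X$ a $Z$-good coloring with $\theta(w,w)$ colors. For a component $M$ of $Z$, put $X_M=\{c\in X:M(c)=M\}$. By Lemma~\ref{lem:components}, $(M,X_M)$ is an even cover, so $X_M$ has an $M$-good coloring with $\theta(w,w)$ colors. Use the same colors for all $M$.

Let $K\subseteq X$ be a monochromatic clique, and let $M$ be the last component such that $K$ meets $X_M$. Choose $c\in K\cap X_M$ and a vertex $y\in M$ that is complete to $K\cap X_M$. Let $c'\in K\sm X_M$, and let $z\in M(c')$ be a neighbor of $c'$. The component $M(c')$ comes before $M$, so $z$ is adjacent to neither $c$ nor $y$. Since $c$ and $c'$ are adjacent vertices of $X$, we have $\pi(\psi(c),\psi(c'))=0$. By Lemma~\ref{lem:components}, the odd path $y\,c\,c'\,z$ is not induced, so $y$ is adjacent to $c'$. Hence $y$ is complete to~$K$.
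\end{proof}

\begin{theorem}\label{thm:level}
The set $C$ has a $Y$-good coloring with $2w^3\,\theta(w,w)$ colors.
\end{theorem}

\begin{proof}
There are $2w$ choices for $S$, and for each of them $w$ choices for $Z$. Since $T$ covers $Y$ and $Y$ covers $C$, the corresponding sets $C_Z$ have union $C$. Apply Lemma~\ref{lem:coverZ} to each of them.
\end{proof}

\section{The binding function}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:cliques}]
We may assume that $G$ is connected. Define the levels $L_i$ as in Section~\ref{sec:levels}. Take two disjoint sets of $2w^3\,32^w$ colors, one for the even levels and one for the odd levels. Give a single color to $L_0$ and a single color to $L_1$. Color each component of each other level with Theorem~\ref{thm:level}. This is possible because $\theta(w,w)<32^w$ by Theorem~\ref{thm:even}.

A monochromatic clique $K$ lies in one component of one level $L_k$. If $k\geq 1$, some vertex of $L_{k-1}$ is complete to $K$. If $k=0$, then $K=\{r\}$, and $r$ has a neighbor. In both cases $K$ is not maximal.
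\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f(w)$ be the supremum of $\chi(G)$ over the graphs $G$ with no odd hole and with $\omega(G)\leq w$. We have $f(1)=1$. Also $f(2)=2$, because a graph with no triangle and no odd hole is bipartite.

Isolated vertices play no role, and every color class in Theorem~\ref{thm:cliques} has a smaller clique number than the whole graph. So for $w\geq 3$,
\[
f(w)\leq 4w^3\,32^w\,f(w-1).
\]
This gives $f(3)<2^{23}$, so the theorem holds for $w\leq 3$. For $w\geq 4$ we have $4w\leq 2^w$, hence $4w^3\,32^w\leq 2^{8w-4}$. By induction,
\[
f(w)\leq 2^{8w-4}\cdot 2^{4(w-1)^2}=2^{4w^2}.\qedhere
\]
\end{proof}

\begin{remark}
The number of colors in Theorem~\ref{thm:cliques} must depend on the clique number. Indeed, Charbit, Penev, Thomass\'e and Trotignon~\cite{CPTT} constructed, for every $k$, a perfect graph in which every coloring with $k$ colors has a monochromatic maximal clique with at least two vertices.
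\end{remark}

\begin{remark}
Apart from Theorem~\ref{thm:even}, the proof of Theorem~\ref{thm:cliques} costs only a factor $4w^3$. So a polynomial bound on $\theta(w,w)$ would give $\chi(G)\leq 2^{O(\omega\log\omega)}$ for the graphs with no odd hole. We do not know whether such a bound holds. We also do not know whether a bound $2^{\omega^{O(1)}}$ holds for the graphs with no induced subdivision of $H$, for every weakly pervasive graph $H$.
\end{remark}

\end{document}
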